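\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\def\R{\mathbb{R}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cF{\mathcal{F}}
\def\cE{\mathcal{E}}
\def\cR{\mathcal{R}}

\begin{document}
\begin{center}
{\huge\rm Supercritical defocusing wave equations:\\[.2cm]
integrability beyond the energy class}\\[1cm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the potential energy of a defocusing wave equation gains a power of
space-time integrability, in every space dimension $n$ and without symmetry.
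The estimate holds for systems, and its constant does not depend on the potential,
which may grow arbitrarily fast. For the nonlinearity $|u|^{p-1}u$ we obtain,
for all finite-energy data and all $p>1$, global weak solutions which belong to
$L^{p+1+2/(n+1)}$ on bounded time intervals. This includes the whole supercritical range,
where the energy controls only the exponent $p+1$. The result is a counterpart for waves
of Serre's estimate for gases, although the energy-momentum tensor is indefinite.
The proof uses a multiplier built from the solution through a Monge-Amp\`ere equation
in space-time. A decay rate for the Klein-Gordon equation follows as well.
\\[.5cm]
{\bf AMS Subject Classification:} 35B40, 35B45, 35D30, 35J96, 35L71.\\[.5cm]
{\bf Key words and phrases:} supercritical wave equation, higher integrability,
compensated integrability, Monge-Amp\`ere equation, Morawetz estimates.
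\end{abstract}

\section{Introduction}

Semilinear wave equations are the simplest Lorentz-invariant description of a
self-interacting field, and their global theory goes back to J\"orgens \cite{jorgens}
and Segal \cite{segal}. The unknown $u$ depends on time and on $x\in\R^n$, and its motion is
governed by the energy
\begin{equation}\label{energy}
  \cE(u,\partial_tu):=\int_{\R^n}\Big[\frac12|\partial_tu|^2+\frac12|\nabla u|^2+F(u)\Big]\,dx\,.
\end{equation}
The model for a repulsive interaction is $F(u)=|u|^{p+1}/(p+1)$, with $p>1$.
It leads to the defocusing equation
\begin{equation}\label{nlw}
  \partial_t^2u-\Delta u+|u|^{p-1}u=0\,.
\end{equation}

If $n\geq3$, the equation is called supercritical when $p>(n+2)/(n-2)$.
In this range the Strichartz theory of finite-energy solutions, for which we refer to
\cite{shatah-struwe}, is not available. Global regularity has been obtained only slightly
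beyond the critical growth \cite{tao-log, colombo-haffter}, and smooth solutions may blow up:
see \cite{tao-blowup} for systems, \cite{swz} for complex-valued fields and \cite{swz2}
for the scalar equation. What remains for arbitrary $p$ is the global weak solution of
Segal and Strauss \cite{segal, strauss}, which the energy places in
\begin{equation}\label{class}
  L^\infty\big(\R;L^{p+1}(\R^n)\big)\,.
\end{equation}

It is then natural to ask whether the equation improves on \eqref{class}, that is, whether
finite-energy data produce solutions in $L^{p+1+\delta}_{\rm loc}(\R^{1+n})$ for some $\delta>0$.
The Morawetz inequality \cite{morawetz} bounds the integral of $|u|^{p+1}/|x|$ when $n\geq3$.
For radial solutions the weight can be traded for a power of $u$, as in \cite{gsv},
and this gives $\delta=2/(n-2)$. Without symmetry, the Morawetz inequality and its weighted
relatives (see e.g.~\cite{yang}) involve the same power $p+1$ as the energy.
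To our knowledge, the question has been open for general supercritical exponents.

In gas dynamics the analogous question has a positive answer. Serre \cite{serre1} proved that the
determinant of a positive semi-definite, divergence-free tensor is more integrable than its
entries suggest, a phenomenon known as compensated integrability. He deduced a space-time bound for the
pressure multiplied by a power of the density. Extensions to other convex cones are given in
\cite{grs}. This theory does not apply to waves. For $n\geq2$ their energy-momentum tensor is
indefinite wherever the Lagrangian is negative, and Serre showed in \cite[\S4.1]{serre2} that his
inequality fails for the tensor of the linear wave equation.

Here we prove that the gain of integrability takes place nevertheless.
We work with vector-valued fields and with the general system
\begin{equation}\label{system}
  \partial_t^2u-\Delta u+\nabla F(u)=g\,,
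\end{equation}
where $F$ is nonnegative and superquadratic, with no convexity and no upper bound on its growth.
Our main result controls the integral of $F(u)|u|^{2/(n+1)}$ on a cube by the $H^1$-norm of $u$ and the
$L^2$-norm of $g$ on the doubled cube. For \eqref{nlw} it answers the question above with
\[
  \delta=\frac2{n+1}\qquad\text{for all } n\geq1 \text{ and } p>1\,.
\]
Two limitations should be kept in mind. The estimate concerns bounded solutions and the weak solutions
obtained by truncating the nonlinearity, and not every distributional solution.
Moreover, we do not determine the best $\delta$: in the supercritical range it is at most
$(p+1)/n$, see Remark~\ref{rmk:upper}.

Let us outline the proof. We test \eqref{system} by $X^a\partial_au+\theta u$, where $X$ is the Minkowski
gradient of a convex function $\psi$ of space and time. After a localization,
$\psi$ is chosen as the solution of
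\[
  \det D^2\psi=|u|^2+\text{const}\,.
\]
Then $X$ is bounded, while the sum of the eigenvalues of $D^2\psi$ dominates $|u|^{2/(n+1)}$.
Two difficulties arise. First, the linear part of the equation produces the term
$|u|^2\Box\theta$, which contains fourth derivatives of $\psi$ and has no sign.
Second, with the usual choice $\theta=\frac12\operatorname{div}X$ the potential is multiplied by
$\Delta\psi-\partial_t^2\psi$, which has no sign either. We remove the second difficulty
by adding to $\theta$ a function of the Lorentzian eigenvalues of $D^2\psi$.

The main point is that the linear part remains nonnegative after this correction.
Two integral identities reduce it to a quadratic form in the third derivatives of $\psi$,
and we check by hand that this form is nonnegative in every dimension.
Several ingredients are borrowed. The use of a Monge-Amp\`ere potential as a test function,
together with the inequality of arithmetic and geometric means, is due to Serre \cite{serre1}.
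The device of differentiating the Monge-Amp\`ere equation twice and integrating against its density is taken
from Kolesnikov \cite{kolesnikov}, as is the bound of the Hessian by the Fisher information.
In one variable, weights with $\psi''=|u|^2$ underlie the bilinear virial identities of Planchon and Vega
\cite{planchon-vega} for the Schr\"odinger equation. Finally, we use that $2\times2$ minors are
null Lagrangians \cite{ball}.

The assumptions and the main statements are collected in Section~\ref{sec:results}.
In Section~\ref{sec:estimate} we construct the multiplier and prove the {\it a priori} estimate.
Section~\ref{sec:weak} deals with weak solutions and their behaviour for large times.
The computations on the Monge-Amp\`ere potential are carried out in the Appendix.

\section{Notation, setting and main results}
\label{sec:results}

We first fix the notation and the hypotheses, and then state the results.

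\subsection{Notation}
Let $n,m\geq1$ and $d:=n+1$. Points of $\R^d$ are denoted by $z=(t,x)$.
The indices $a,b,c$ run from $0$ to $n$, with $\partial_0=\partial_t$, while $j,k$ run from $1$ to $n$.
An index appearing once above and once below is summed.
We write $\partial v$ for the space-time gradient of $v$, and we set
\[
  \eta:=\diag(-1,1,\ldots,1)\,,\qquad
  \Box:=\partial_t^2-\Delta=-\eta^{ab}\partial_a\partial_b\,.
\]
For a matrix $A$ and covectors $y,y'$ we put $A(y,y'):=A^{ab}y_ay'_b$. When $A$ is applied to the gradients of
$\R^m$-valued functions, the components are summed.

The symbols $|\cdot|$ and $\tr$ always denote the Euclidean norm and trace, and $\|\cdot\|_2$ is the $L^2$-norm.
By $Q_R$ we mean an open cube of $\R^d$ with side $2R$ and edges parallel to the axes. Cubes appearing
in the same formula are concentric. The letter $C$ stands for constants depending only on $n$.

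\subsection{Assumptions}

\noindent{\bf Assumptions on the potential.} We always suppose that
\begin{equation}\tag{H1}\label{H1}
  F\in C^1(\R^m)\,,\qquad 0\leq2F(u)\leq u\cdot\nabla F(u)\quad\forall\,u\in\R^m\,,
\end{equation}
and we define the nonnegative functions
\[
  G(u):=\frac12\,u\cdot\nabla F(u)-F(u)\,,\qquad P(u):=\min\{F(u),G(u)\}\,.
\]
The function $G$ plays the role of the pressure. If $u\cdot\nabla F\geq qF$ for some $q>2$, then $P$ is comparable to $F$.
Terms of linear growth in the equation, such as the one coming from the concave part of a double-well potential,
can be included in $g$.

For the Cauchy problem we require in addition that
\begin{equation}\tag{H2}\label{H2}
  F(u)=\int_0^{|u|}\gamma(r)\,r\,dr\,,
\end{equation}
where $\gamma:[0,\infty)\to[0,\infty)$ is continuous and nondecreasing and $r\mapsto r\gamma(r)$ is locally
Lipschitz on $[0,\infty)$. Note that \eqref{H2} implies \eqref{H1}.
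The choice $\gamma(r)=\mu^2+r^{p-1}$ gives \eqref{nlw} for $\mu=0$ and the Klein-Gordon equation for $\mu>0$.

\medskip
\noindent{\bf Assumptions on the initial data.} We take
\begin{equation}\label{data}
  (u_0,u_1)\in H^1(\R^n;\R^m)\times L^2(\R^n;\R^m)\,,\qquad E_0:=\cE(u_0,u_1)<\infty\,.
\end{equation}
For $T>0$ we set $N_T:=\|u_0\|_2+2T\sqrt{2E_0}$ if $\gamma(0)=0$, and $N_T:=\sqrt{2E_0/\gamma(0)}$ otherwise.

\subsection{Formulation of the problem and main results}

\begin{defin}\label{def:adm}
Let $Q$ be a cube and $g\in L^2(Q;\R^m)$. A distributional solution $u\in H^1(Q;\R^m)$ of \eqref{system} is
admissible if $u$ is locally bounded or $\nabla F$ has at most linear growth.
\end{defin}

\begin{defin}\label{def:weak}
A global weak solution with data $(u_0,u_1)$ is a function $u$ such that $(u,\partial_tu)$ is weakly continuous
from $\R$ to $H^1\times L^2$ and equals $(u_0,u_1)$ at $t=0$, $\nabla F(u)\in L^1_{\rm loc}(\R^d)$,
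equation \eqref{system} holds in distributions with $g=0$, and $\cE(u(t),\partial_tu(t))\leq E_0$ for all $t\in\R$.
\end{defin}

\begin{thm}\label{thm1}
Assume \eqref{H1}. Every admissible solution of \eqref{system} in $Q_{2R}$ satisfies
\begin{equation}\label{main}
  \int_{Q_R}P(u)\,|u|^{\frac2{n+1}}\leq
  \frac CR\Big(\int_{Q_{2R}}|u|^2\Big)^{\frac1{n+1}}
  \int_{Q_{2R}}\Big(|\partial u|^2+\frac{|u|^2}{R^2}+R^2|g|^2\Big)\,,
\end{equation}
where $C$ depends only on $n$.
\end{thm}

\begin{thm}\label{thm2}
Assume \eqref{H2} and \eqref{data}. There is a global weak solution such that, for every $T>0$,
\begin{equation}\label{slab}
  \int_{-T}^T\int_{\R^n}P(u)\,|u|^{\frac2{n+1}}\leq
  C\big(TN_T^2\big)^{\frac1{n+1}}\Big(E_0+\frac{N_T^2}{T^2}\Big)\,.
\end{equation}
\end{thm}

\begin{cor}\label{cor}
Let $p>1$, $\mu\geq0$, $\gamma(r)=\mu^2+r^{p-1}$ and $q:=p+1+\frac2{n+1}$.
The solution of Theorem~\ref{thm2} belongs to $L^q((-T,T)\times\R^n)$ for every $T>0$.
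If $\mu>0$, then for $T\geq1/\mu$
\[
  \frac1T\int_{-T}^T\|u(t)\|_{L^q}^q\,dt\leq
  C_{n,p}\,\mu^{-\frac2{n+1}}\,E_0^{\frac{n+2}{n+1}}\,T^{-\frac n{n+1}}\,.
\]
\end{cor}

\section{The {\it a priori} estimate}
\label{sec:estimate}

We begin with a linear statement which does not involve the potential. We then prove \eqref{main}
for smooth functions, and remove the smoothness at the end of the section.
The cubes are centred at the origin.

\subsection{The multiplier}

We use the following theorem of Li \cite{li}, see also \cite{caffarelli-li}.
Let $\rho\in C^\infty(\R^d)$ be positive and periodic with cell $Q_2$, and let $\alpha>0$ be given by
$\alpha^d|Q_2|=\int_{Q_2}\rho$. Then there is a smooth periodic function $\varphi$ such that
\begin{equation}\label{MA}
  \psi(z):=\frac\alpha2|z|^2+\varphi(z)\qquad\text{satisfies}\qquad D^2\psi>0\,,\quad\det D^2\psi=\rho\,.
\end{equation}

\begin{prop}\label{prop:mult}
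Let $v\in C_c^\infty(Q_2;\R^m)$ be nonzero. There are a smooth vector field $X$ and a smooth function $\theta$ on $Q_2$
such that $\kappa:=\theta-\frac12\partial_aX^a$ and $Mv:=X^a\partial_av+\theta v$ satisfy
\begin{gather}
  \theta\geq0\,,\qquad\kappa\geq0\,,\qquad\theta+\kappa\geq\tfrac13|v|^{2/d}\,,\label{m1}\\
  \sup_{Q_2}|X|\leq C\|v\|_2^{2/d}\,,\qquad\|Mv\|_2\leq C\|v\|_2^{2/d}\|\partial v\|_2\,,\label{m2}\\
  \int_{Q_2}\Box v\cdot Mv\geq0\,.\label{m3}
\end{gather}
\end{prop}

\begin{proof}
Let $\rho$ be the periodic extension of $|v|^2+|Q_2|^{-1}\|v\|_2^2$, and let $\psi$ be as in \eqref{MA}.
We adopt the notation of the Appendix: in particular $H=D^2\psi$, $\hat H=\eta H\eta$, $s=\eta^{ab}\psi_{ab}$ and
$\ell=\partial\log\rho$. We set $X^a:=\eta^{ab}\partial_b\psi$, so that $\partial_aX^a=s$,
and we define $\kappa$ and $\theta$ by \eqref{kappa}. Then \eqref{m1} follows from Lemma~\ref{lem:bounds},
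because $\rho\geq|v|^2$.

\medskip
\noindent{\bf Size.} On every line parallel to the $a$-th axis, $\partial_a\varphi$ has period $4$,
vanishes somewhere, and has derivative larger than $-\alpha$. Hence $|\partial_a\varphi|\leq4\alpha$.
As $(4\alpha)^d=2\|v\|_2^2$, we get
\[
  \Lambda:=\sup_{Q_2}|X|=\sup_{Q_2}|\partial\psi|\leq C\|v\|_2^{2/d}\,.
\]
Let $\Gamma:=\sum_c\Gamma_{cc}$. Since $\Gamma_{cc}$ is the squared Hilbert-Schmidt norm of
$H^{-1/2}(\partial_cH)H^{-1/2}$, the Cauchy-Schwarz inequality gives $|\partial\tr H|\leq\Gamma^{1/2}\tr H$.
Moreover, by \eqref{id1},
\[
  \int_{Q_2}|v|^2\Gamma\leq\int_{Q_2}\rho\,\Gamma=\int_{Q_2}\frac{|\partial\rho|^2}\rho\leq4\|\partial v\|_2^2\,.
\]
Writing $\tr H=\sum_a\partial_a^2\psi$ and integrating by parts, we obtain
\[
  \|v\tr H\|_2^2\leq\Lambda\int_{Q_2}\big(2|v||\partial v|+|v|^2\Gamma^{1/2}\big)\tr H
  \leq4\Lambda\|\partial v\|_2\|v\tr H\|_2\,.
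\]
Since $0\leq\theta\leq\frac12\tr H$ by Lemma~\ref{lem:bounds}, we conclude that
$\|Mv\|_2\leq3\Lambda\|\partial v\|_2$, and \eqref{m2} is proved.

\medskip
\noindent{\bf Sign.} Integration by parts yields
\begin{align*}
  \int_{Q_2}\Box v\cdot X^a\partial_av&=\int_{Q_2}\Big[\hat H(\partial v,\partial v)-\frac s2\,\eta(\partial v,\partial v)\Big]\,,\\
  \int_{Q_2}\Box v\cdot\theta v&=\int_{Q_2}\Big[\theta\,\eta(\partial v,\partial v)+\frac12\,\eta(\partial\rho,\partial\theta)\Big]\,.
\end{align*}
The form $A:=\hat H+\kappa\eta$ is nonnegative by Lemma~\ref{lem:bounds}.
As $\partial\rho=2\sum_iv_i\,\partial v_i$ and $|v|^2\leq\rho$, we have
$A(\partial\rho,\partial\rho)\leq4\rho\,A(\partial v,\partial v)$. Therefore
\[
  \int_{Q_2}\Box v\cdot Mv\geq\frac14\int_{Q_2}\rho\,\big[A(\ell,\ell)+2\eta(\ell,\partial\theta)\big]\,,
\]
and the right-hand side is nonnegative by Corollary~\ref{cor:sign}.
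\end{proof}

\subsection{The estimate for smooth functions}

The errors due to the localization are controlled by a standard virial bound.

\begin{lem}\label{lem:virial}
Let $u$ be an admissible solution in a cube $Q$, and let $K\subset Q$ be compact.
There is a constant $C'$, depending only on $K$ and $Q$, such that
\[
  \int_Ku\cdot\nabla F(u)\leq C'\int_Q\big(|\partial u|^2+|u|^2+|g|^2\big)\,.
\]
\end{lem}
\begin{proof}
Take $\zeta\in C_c^\infty(Q)$ with $\zeta\geq0$ and $\zeta=1$ on $K$.
Since $\nabla F(u)\in L^2_{\rm loc}(Q)$, we may test the equation by $\zeta u$. This gives
\[
  \int_Q\zeta\,u\cdot\nabla F(u)=\int_Q\big[\zeta\,g\cdot u-\eta(\partial u,\partial(\zeta u))\big]\,,
\]
and the integrand on the left is nonnegative.
\end{proof}

Let now $u$ be smooth in a neighbourhood of $\overline{Q_{7/4}}$, and put $g:=\Box u+\nabla F(u)$. We claim that
\begin{equation}\label{smooth}
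  \int_{Q_1}P(u)|u|^{2/d}\leq C\Big(\int_{Q_{7/4}}|u|^2\Big)^{1/d}J\,,\qquad
  J:=\int_{Q_{7/4}}\big(|\partial u|^2+|u|^2+|g|^2\big)\,.
\end{equation}

\noindent{\bf Localization.} Fix $\chi\in C_c^\infty(Q_{3/2})$ with $0\leq\chi\leq1$ and $\chi=1$ on $Q_1$.
We may assume that $v:=\chi u$ is nonzero. It solves
\[
  \Box v+\chi\nabla F(u)=\tilde g:=\chi g+\Box(\chi u)-\chi\Box u\,,
\]
and $\|\tilde g\|_2^2+\|\partial v\|_2^2\leq CJ$. We multiply by the function $Mv$ of Proposition~\ref{prop:mult}.
By \eqref{m2} and \eqref{m3},
\begin{equation}\label{tested}
  \int\chi\nabla F(u)\cdot Mv\leq\|\tilde g\|_2\|Mv\|_2\leq C\|v\|_2^{2/d}J\,.
\end{equation}

\noindent{\bf The potential term.} We have
\[
  \chi\nabla F(u)\cdot Mv=\chi^2X^a\partial_a\big(F(u)\big)+\big(\chi X^a\partial_a\chi+\theta\chi^2\big)\,u\cdot\nabla F(u)\,.
\]
We integrate the first term by parts, and use $u\cdot\nabla F=2F+2G$ and $\partial_aX^a=2\theta-2\kappa$.
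The result is
\[
  \int\chi\nabla F(u)\cdot Mv=2\int\chi^2\big(\theta G(u)+\kappa F(u)\big)+2\int\chi\,(X^a\partial_a\chi)\,G(u)\,.
\]
By \eqref{m1}, the first term on the right is at least $\frac23\int_{Q_1}P(u)|u|^{2/d}$.
Since $0\leq2G\leq u\cdot\nabla F$, the absolute value of the second one is at most $C\|v\|_2^{2/d}J$,
by \eqref{m2} and Lemma~\ref{lem:virial}. Together with \eqref{tested}, this proves \eqref{smooth}.

\subsection{Extension to admissible solutions}

We complete the proof of Theorem~\ref{thm1}. Replacing $u(z)$, $F$ and $g(z)$ by $u(Rz)$, $R^2F$ and $R^2g(Rz)$
preserves \eqref{H1} and multiplies both sides of \eqref{main} by $R^{2-d}$. We can thus take $R=1$.

Let $u$ be admissible in $Q_2$ and let $u_\varepsilon:=u*\varrho_\varepsilon$, where $\varrho_\varepsilon$ is a standard mollifier.
For small $\varepsilon$, in $Q_{7/4}$ we have
\[
  g_\varepsilon:=\Box u_\varepsilon+\nabla F(u_\varepsilon)
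  =g*\varrho_\varepsilon+\nabla F(u_\varepsilon)-\nabla F(u)*\varrho_\varepsilon\,.
\]
Under either alternative of Definition~\ref{def:adm}, $\nabla F(u_\varepsilon)\to\nabla F(u)$ in $L^2(Q_{7/4})$.
Hence $g_\varepsilon\to g$ in $L^2(Q_{7/4})$, while $u_\varepsilon\to u$ in $H^1(Q_{7/4})$ and almost everywhere.
We apply \eqref{smooth} to $u_\varepsilon$, and Fatou's lemma gives \eqref{main}.

\section{Weak solutions and their asymptotic behaviour}
\label{sec:weak}

In this section we assume \eqref{H2} and \eqref{data}, and we prove Theorem~\ref{thm2} and Corollary~\ref{cor}.
The approximation is the classical one of \cite{strauss}. The new information is that \eqref{main} is uniform
with respect to the truncation.

\subsection{The approximated problem}

For $\lambda>0$, let $F_\lambda$, $G_\lambda$ and $P_\lambda$ be the functions associated with
$\gamma_\lambda(r):=\gamma(\min\{r,\lambda\})$. Then $F_\lambda$ satisfies \eqref{H1}, $F_\lambda\leq F$, and
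$\nabla F_\lambda$ is globally Lipschitz. On $\{|u|\leq\lambda\}$ we have $F_\lambda=F$ and $P_\lambda=P$.
By the standard theory (see \cite{shatah-struwe}), the problem
\[
  \Box u_\lambda+\nabla F_\lambda(u_\lambda)=0\,,\qquad(u_\lambda,\partial_tu_\lambda)(0)=(u_0,u_1)
\]
has a unique solution in $C(\R;H^1)\cap C^1(\R;L^2)$, and its energy is conserved. Consequently
\begin{equation}\label{unif}
  \int_{\R^n}\Big[\frac12|\partial u_\lambda(t)|^2+F_\lambda(u_\lambda(t))\Big]\leq E_0\quad\forall\,t\in\R\,,\qquad
  \sup_{|t|\leq2T}\|u_\lambda(t)\|_2\leq N_T\,.
\end{equation}
The second bound follows by integrating $\partial_tu_\lambda$ in time if $\gamma(0)=0$,
and from $2F_\lambda(u)\geq\gamma(0)|u|^2$ otherwise.

\begin{lem}\label{lem:slab}
Inequality \eqref{slab} holds with $u_\lambda$ and $P_\lambda$ in place of $u$ and $P$.
\end{lem}
\begin{proof}
The function $u_\lambda$ is admissible in every cube. We tile $(-T,T)\times\R^n$ by cubes $Q_T$.
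The doubled cubes lie in $(-2T,2T)\times\R^n$ and overlap at most $2^n$ times.
On each of them $\int|u_\lambda|^2\leq4TN_T^2$, by \eqref{unif}. Summing \eqref{main} over the tiling, we find
\[
  \int_{-T}^T\int_{\R^n}P_\lambda(u_\lambda)|u_\lambda|^{2/d}\leq
  \frac CT\big(TN_T^2\big)^{1/d}\int_{-2T}^{2T}\int_{\R^n}\Big(|\partial u_\lambda|^2+\frac{|u_\lambda|^2}{T^2}\Big)\,,
\]
and we conclude by \eqref{unif}.
\end{proof}

\subsection{The limit problem}

\noindent{\bf Compactness.} By \eqref{unif} and the theorems of Rellich and Ascoli, along a sequence $\lambda\to\infty$
we have $u_\lambda\to u$ in $C([-T,T];L^2_{\rm loc})$ for every $T$, and almost everywhere in $\R^d$.
Moreover $u$ is weakly continuous in $H^1$, and $u_\lambda(t)\rightharpoonup u(t)$ in $H^1$ for every $t$.
For any $r>0$,
\[
  |\nabla F_\lambda(u_\lambda)|\leq r\gamma(r)+r^{-1}\,u_\lambda\cdot\nabla F_\lambda(u_\lambda)\,.
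\]
By Lemma~\ref{lem:virial}, the family $\nabla F_\lambda(u_\lambda)$ is then uniformly integrable on compact sets.
Vitali's theorem shows that it converges to $\nabla F(u)$ in $L^1_{\rm loc}(\R^d)$, so that $u$ solves the equation.

\medskip
\noindent{\bf Initial data and energy.} Let $\phi\in C_c^\infty(\R^n;\R^m)$. The functions
\[
  \frac d{dt}\int_{\R^n}\partial_tu_\lambda\cdot\phi=\int_{\R^n}\big(u_\lambda\cdot\Delta\phi-\nabla F_\lambda(u_\lambda)\cdot\phi\big)
\]
converge in $L^1_{\rm loc}(\R)$, so their primitives converge locally uniformly.
In view of \eqref{unif}, $\partial_tu$ is weakly continuous in $L^2$ and
$\partial_tu_\lambda(t)\rightharpoonup\partial_tu(t)$ for every $t$. In particular the initial data are attained.
The energy inequality follows from \eqref{unif}, weak lower semicontinuity and Fatou's lemma.

\medskip
\noindent{\bf Higher integrability.} The nonnegative functions $P_\lambda(u_\lambda)|u_\lambda|^{2/d}$ converge almost everywhere
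to $P(u)|u|^{2/d}$. Lemma~\ref{lem:slab} and Fatou's lemma give \eqref{slab}, and Theorem~\ref{thm2} is proved.

\subsection{Large times and large amplitudes}

Let $\gamma(r)=\mu^2+r^{p-1}$. Then
\[
  F(u)\geq\frac{|u|^{p+1}}{p+1}\,,\qquad G(u)=\frac{p-1}{2(p+1)}|u|^{p+1}\,,
\]
so that $P(u)|u|^{2/d}\geq c_p|u|^q$ for some $c_p>0$. This gives the first assertion of Corollary~\ref{cor}.
If $\mu>0$ and $T\geq1/\mu$, then $N_T^2=2E_0/\mu^2$ and $N_T^2/T^2\leq2E_0$.
The second assertion follows on dividing \eqref{slab} by $T$.

\begin{rmk}
Suppose that a solution in $C([0,T_*);H^1)\cap C^1([0,T_*);L^2)$ is bounded on $[0,T]\times\R^n$ for every $T<T_*$.
By uniqueness, it coincides there with $u_\lambda$ for large $\lambda$.
Hence, if $T_*$ is finite, it belongs to $L^q((0,T_*)\times\R^n)$, even when it blows up at $T_*$.
\end{rmk}

\begin{rmk}\label{rmk:upper}
Let $n\geq3$, $p\geq(n+2)/(n-2)$, $\mu=0$ and $m=1$. Then no bound in $L^{q'}_{\rm loc}$ in terms of the norm of the data
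in $(H^1\cap L^{p+1})\times L^2$ can hold for $q'>(p+1)(n+1)/n$. To see this, take $\phi\in C_c^\infty(\R^n)$ equal to $1$ on $\{|x|\leq2\}$, and set
\[
  u_0(x):=A\phi(x/r)\,,\qquad u_1:=0\,,\qquad r:=A^{-(p+1)/n}\,.
\]
These data stay bounded as $A\to\infty$. Let $y$ be the periodic solution of $y''+|y|^{p-1}y=0$ with $y(0)=1$ and $y'(0)=0$.
By finite speed of propagation, for $\lambda\geq A$ we have $u_\lambda=Ay(A^{(p-1)/2}t)$ on $\{|t|<r,\,|x|<r\}$.
The integral of $|u|^{q'}$ over this set is therefore at least a fixed multiple of
$A^{q'}r^{n+1}=A^{q'-(p+1)(n+1)/n}$.
\end{rmk}

\appendix
\section{An auxiliary result}

Let $\psi$ be a smooth function on $\R^d$ whose Hessian $H=(\psi_{ab})$ is positive definite and periodic.
All integrals are taken over a cell. We denote by $(\psi^{ab})$ the inverse of $H$ and by $\psi_{abc}$ the third derivatives, and we set
\begin{gather*}
  \rho:=\det H\,,\qquad\ell:=\partial\log\rho\,,\qquad s:=\eta^{ab}\psi_{ab}\,,\qquad
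  \hat H^{ab}:=\eta^{aa'}\eta^{bb'}\psi_{a'b'}\,,\\
  \Gamma_{ab}:=\tr\big(H^{-1}(\partial_aH)H^{-1}(\partial_bH)\big)\,.
\end{gather*}

Since $H$ is positive definite, $H$ and $\eta$ can be diagonalized simultaneously. Thus, given a point, there is
a Lorentz transformation preserving the time orientation after which
\[
  H=\diag(h_0,h_1,\ldots,h_n)\,,\qquad h_a>0\,,
\]
at that point. We call such coordinates {\it adapted}. The numbers $-h_0,h_1,\ldots,h_n$ are the eigenvalues of $\eta H$.
We put
\[
  \omega_j:=\frac{h_0}{h_0+h_j}\,,\qquad\sigma_j:=1-\omega_j\,,\qquad\Sigma:=\sum_j\sigma_j\,,\qquad\beta:=1+\Sigma\,,
\]
and we define
\begin{equation}\label{kappa}
  \kappa:=\frac{h_0}2\prod_j\omega_j\,,\qquad\theta:=\frac s2+\kappa\,.
\end{equation}
Let $\tau$ be the future-directed unit timelike vector with $(H+h_0\eta)\tau=0$.
Finally, in adapted coordinates we write $Y_{ca}:=\psi_{caa}/h_a$.

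\begin{lem}[Derivatives]\label{lem:der}
The functions $h_0$, $\tau$ and $\kappa$ are smooth and periodic. At a given point, in adapted coordinates,
\begin{gather}
  \ell_c=\sum_aY_{ca}\,,\qquad\partial_ch_0=h_0Y_{c0}\,,\qquad\partial_c\tau^0=0\,,\qquad
  \partial_c\tau^j=-\frac{\psi_{0jc}}{h_0+h_j}\,,\label{der1}\\
  \partial_c\log\kappa=\beta Y_{c0}-\sum_j\sigma_jY_{cj}\,.\label{der2}
\end{gather}
\end{lem}
\begin{proof}
The eigenvalue $-h_0$ is the only negative one, hence it is simple. So $h_0$ and $\tau$ are smooth functions of $H$.
At the given point $\tau=(1,0,\ldots,0)$, and \eqref{der1} follows by differentiating $\log\det H$,
the normalization of $\tau$ and the relation $(H+h_0\eta)\tau=0$.

Next, the matrix $K:=H+h_0\eta+(\eta\tau)\otimes(\eta\tau)$ is smooth and has determinant $\prod_j(h_0+h_j)$.
Hence $\kappa=h_0^{n+1}/(2\det K)$ is smooth. At the given point $K$ is diagonal, $\partial_cK_{00}=0$ and
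$\partial_cK_{jj}=h_jY_{cj}+h_0Y_{c0}$. Therefore
\[
  \partial_c\log\kappa=(n+1)Y_{c0}-\sum_j\big(\sigma_jY_{cj}+\omega_jY_{c0}\big)\,,
\]
which is \eqref{der2}.
\end{proof}

\begin{lem}[Pointwise bounds]\label{lem:bounds}
We have
\[
  0<\kappa\leq\frac{h_0}2e^{-\Sigma}\,,\qquad0\leq\theta\leq\frac12\tr H\,,\qquad\theta+\kappa\geq\frac13\rho^{1/d}\,,
\]
and the form $\hat H+\kappa\eta$ is nonnegative. Here $\tr H$ is taken in the original coordinates.
\end{lem}
\begin{proof}
The first bound follows from $\omega_j\leq e^{-\sigma_j}$. In adapted coordinates
$\hat H+\kappa\eta$ is diagonal with entries $h_0-\kappa$ and $h_j+\kappa$, so it is nonnegative.

Let $r:=\sum_jh_j/h_0$. Then $s=h_0(r-1)$ and $\prod_j\omega_j\geq e^{-r}$. Hence $2\theta\geq h_0(r-1+e^{-r})\geq0$.
Since $r+3e^{-r}\geq1+\log3>2$, we also have
\[
  2(\theta+\kappa)\geq h_0(r-1+2e^{-r})\geq\frac13h_0(1+r)=\frac13\sum_ah_a\geq\frac d3\rho^{1/d}\,,
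\]
and $d\geq2$. Finally, the quadratic form $H$ is at least $h_0$ on every unit timelike vector.
In the original coordinates this gives $h_0\leq\psi_{00}$, so that $2\theta\leq s+h_0\leq\sum_j\psi_{jj}\leq\tr H$.
\end{proof}

We introduce the operators $D^a:=\psi^{ab}\partial_b$, the covector field $\xi:=h_0^{3/2}\eta\tau$, and the scalars
\begin{align*}
  \cB&:=\psi^{cc'}\,\partial_c\hat H^{ab}\,\partial_{c'}\psi_{ab}+\hat H^{ab}\Gamma_{ab}\,,\\
  \cC&:=(D^a\xi_a)^2-D^a\xi_b\,D^b\xi_a\,,\\
  \cK&:=\kappa\,\eta(\ell,\ell)+2\eta(\ell,\partial\kappa)\,.
\end{align*}
They are invariant under Lorentz changes of coordinates. The first identity below is the periodic form of one in
\cite[\S2]{kolesnikov}.

\begin{lem}[Integral identities]\label{lem:id}
We have
\begin{align}
  \int\rho\,\ell_c^2&=\int\rho\,\Gamma_{cc}\qquad\text{for every }c\,,\label{id1}\\
  \int\rho\,\big[\hat H(\ell,\ell)+\eta(\ell,\partial s)\big]&=\int\rho\,\cB\,,\label{id2}\\
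  \int\rho\,\cC&=0\,.\label{id3}
\end{align}
\end{lem}
\begin{proof}
The cofactor matrix $\rho\,\psi^{ab}$ is divergence-free. Hence each $D^a$ is skew-symmetric on periodic functions
with respect to the measure $\rho\,dz$, and the operator $L:=\psi^{ab}\partial_a\partial_b$ satisfies
\[
  \int\rho\,f_1Lf_2=-\int\rho\,\psi^{ab}\partial_af_1\,\partial_bf_2
\]
for all smooth periodic $f_1,f_2$. Differentiating $\log\det H$ twice, we find
\[
  \partial_a\ell_b=L\psi_{ab}-\Gamma_{ab}\,.
\]
Since $\int\rho\,\ell_c^2=-\int\rho\,\partial_c\ell_c$ and $\int\rho\,L\psi_{cc}=0$, we obtain \eqref{id1}.

As $\partial_a\hat H^{ab}=\eta^{bc}\partial_cs$, the left-hand side of \eqref{id2} equals
\[
  \int\partial_a(\rho\hat H^{ab})\,\ell_b=-\int\rho\,\hat H^{ab}\big(L\psi_{ab}-\Gamma_{ab}\big)=\int\rho\,\cB\,.
\]

Finally, $D^a$ is the derivative with respect to the $a$-th of the local coordinates $\partial\psi(z)$, so the $D^a$ commute.
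Two integrations by parts give $\int\rho\,D^a\xi_aD^b\xi_b=\int\rho\,D^b\xi_aD^a\xi_b$, which is \eqref{id3}.
\end{proof}

\begin{lem}[Positivity]\label{lem:pos}
At every point, $\cB+\frac23\cC+\cK\geq0$.
\end{lem}
\begin{proof}
We fix a point and use adapted coordinates. The three terms are homogeneous of degree one in $\psi$,
so we may assume that $h_0=1$ at this point. By Lemma~\ref{lem:bounds}, $\kappa\leq\frac12e^{-\Sigma}$.

\medskip
\noindent{\bf Decomposition.} Let $\nu_0:=-1$ and $\nu_j:=h_j$. Then
\[
  \cB=\sum_{a,b,c}\frac{\psi_{abc}^2}{h_ah_bh_c}\big(\nu_a\nu_b+\nu_a^2\big)\,.
\]
Grouping the permutations of the indices, we get
\begin{align*}
  \cB={}&\sum_c\Big[2h_cY_{cc}^2+\frac1{h_c}\sum_{a\neq c}\big(\nu_c^2+2\nu_c\nu_a+3\nu_a^2\big)Y_{ca}^2\Big]\\
  &+2\sum_{a<b<c}\frac{\psi_{abc}^2}{h_ah_bh_c}\big(\nu_a^2+\nu_b^2+\nu_c^2+\nu_a\nu_b+\nu_b\nu_c+\nu_a\nu_c\big)\,.
\end{align*}
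By \eqref{der1},
\[
  D^0\xi_0=-\frac32Y_{00}\,,\quad D^j\xi_0=-\frac{3Y_{j0}}{2h_j}\,,\quad
  D^0\xi_j=-\omega_jY_{j0}\,,\quad D^k\xi_j=-\frac{\omega_j\psi_{0jk}}{h_k}\,.
\]
Hence, with $U:=\sum_j\omega_jY_{0j}$,
\[
  \cC=U^2+3Y_{00}U-\sum_j\omega_j^2Y_{0j}^2-3\sum_j\frac{\omega_j}{h_j}Y_{j0}^2
  -2\sum_{j<k}\frac{\omega_j\omega_k}{h_jh_k}\psi_{0jk}^2\,.
\]
By \eqref{der2}, with $Z_c:=\sum_j\sigma_jY_{cj}$,
\[
  \cK=\sum_c\eta^{cc}\,\kappa\,\big[\ell_c^2+2\ell_c(\beta Y_{c0}-Z_c)\big]\,.
\]
It follows that $\cB+\frac23\cC+\cK=\cR+\sum_c\cF_c$, where $\cR$ contains the derivatives with three distinct indices
and $\cF_c$ is a quadratic form in $Y_{c0},\ldots,Y_{cn}$. We show that each piece is nonnegative.

\medskip
\noindent{\bf Distinct indices.} If all three indices are spatial, the coefficient in $\cR$ is positive.
The coefficient of $2\psi_{0jk}^2/(h_jh_k)$ is
\[
  1-h_j-h_k+h_j^2+h_jh_k+h_k^2-\frac23\omega_j\omega_k
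  \geq\frac13-(h_j+h_k)+\frac34(h_j+h_k)^2\,,
\]
and the right-hand side equals $\frac34(h_j+h_k-\frac23)^2$.

\medskip
\noindent{\bf The spatial blocks.} Fix $j$ and write $y_a:=Y_{ja}$. We have
$\ell_j^2+2\ell_j(\beta y_0-Z_j)\geq-(\beta y_0-Z_j)^2$. For $k\neq j$ we keep only the term $2h_jh_k$ in the coefficient of $y_k^2$.
This gives
\[
  \cF_j\geq\frac1{h_j}\Big(h_j^2-2h_j+3-\frac2{1+h_j}\Big)y_0^2+2\sum_kh_ky_k^2-\kappa(\beta y_0-Z_j)^2\,.
\]
For $h>0$ we have $\frac2{1+h}\geq\frac{3-h}2$, and therefore
\[
  h^2-2h+3-\frac2{1+h}=(h-1)^2+\frac{2h}{1+h}\geq\frac{h^2}2-\frac h2+1\geq\Big(\sqrt2-\frac12\Big)h\geq\frac9{10}h\,.
\]
Since $\sigma_k^2/h_k\leq\sigma_k$, the Cauchy-Schwarz inequality yields
\[
  (\beta y_0-Z_j)^2\leq\Big(\frac{10}9\beta^2+\frac\Sigma2\Big)\Big(\frac9{10}y_0^2+2\sum_kh_ky_k^2\Big)\,.
\]
Moreover,
\[
  \kappa\Big(\frac{10}9\beta^2+\frac\Sigma2\Big)\leq\frac59(1+\Sigma)^2e^{-\Sigma}+\frac14\Sigma e^{-\Sigma}
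  \leq\frac{20}{9e}+\frac1{4e}<1\,.
\]
Hence $\cF_j\geq0$.

\medskip
\noindent{\bf The time block.} Write $y_a:=Y_{0a}$ and $V:=y_0+U$, so that $\ell_0=V+Z_0$. Then
\begin{gather*}
  2y_0^2+\frac23\big(U^2+3y_0U\big)=\frac23\big(V^2+Vy_0+y_0^2\big)\,,\\
  -\ell_0^2-2\ell_0(\beta y_0-Z_0)=-V^2-2\beta Vy_0+Z_0^2-2\beta y_0Z_0\,.
\end{gather*}
Consequently
\[
  \cF_0=\Big(\frac23-\kappa\Big)V^2+\Big(\frac23-2\kappa\beta\Big)Vy_0+\frac23y_0^2+\kappa Z_0^2
  +\sum_j\big(b_jy_j^2-2\kappa\beta\sigma_jy_0y_j\big)\,,
\]
where $b_j:=1-2h_j+3h_j^2-\frac23\omega_j^2$. A direct expansion shows that
\[
  b_j-\sigma_j=\omega_j^2\Big[3h_j^4+h_j(2h_j-1)^2+3\Big(h_j-\frac13\Big)^2\Big]\geq0\,.
\]
Completing squares, the sum over $j$ is thus at least $-\kappa^2\beta^2\Sigma\,y_0^2$. Now
\[
  \kappa^2\beta^2\Sigma\leq\frac14\Sigma(1+\Sigma)^2e^{-2\Sigma}\leq e^{-2}<\frac16\,,
\]
the maximum being attained at $\Sigma=1$. Setting $w:=\kappa\beta$, we have
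$\kappa\leq w\leq\frac12(1+\Sigma)e^{-\Sigma}\leq\frac12$, and we arrive at
\[
  \cF_0\geq\Big(\frac23-w\Big)V^2+\Big(\frac23-2w\Big)Vy_0+\frac12y_0^2\,.
\]
The discriminant $(\frac23-2w)^2-2(\frac23-w)$ is convex in $w$ and negative at $w=0$ and $w=\frac12$.
Hence $\cF_0\geq0$.
\end{proof}

\begin{cor}\label{cor:sign}
We have
\[
  \int\rho\,\big[(\hat H+\kappa\eta)(\ell,\ell)+2\eta(\ell,\partial\theta)\big]\geq0\,.
\]
\end{cor}
\begin{proof}
Since $2\theta=s+2\kappa$, by \eqref{id2} and \eqref{id3} the integral equals $\int\rho\,(\cB+\frac23\cC+\cK)$.
It is nonnegative by Lemma~\ref{lem:pos}.
\end{proof}

\end{document}
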